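# The exponent 43/77 in the Rankin–Selberg problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the error term in the Rankin–Selberg problem is $O(X^{43/77+\varepsilon})$, for both holomorphic and Maass cusp forms. The best previous exponent was $4/7=44/77$. The result follows from the bound $T^{43/34+\varepsilon}$ for the second moment of a $\mathrm{GL}(3)$ $L$-function on the critical line, which improves the previous bound $T^{4/3+\varepsilon}$. The main tool is a new large sieve inequality for Kloosterman sums.

## 1. Introduction

Let $\phi$ be a holomorphic Hecke cusp form or a Hecke–Maass cusp form for $\mathrm{SL}_2(\mathbb Z)$, with normalised Hecke eigenvalues $\lambda_\phi(n)$. Put
$$\Delta_2(X,\phi)=\sum_{n\le X}\lambda_\phi(n)^2-\frac{L(1,\mathrm{Sym}^2\phi)}{\zeta(2)}X .$$
The bound $\Delta_2(X,\phi)\ll X^{\vartheta+\varepsilon}$ is known with the following exponents.

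| Source | $\vartheta$ |
|---|---|
| Rankin [Ra], Selberg [Se] | $3/5$ |
| Huang [H1] | $3/5-1/560=0.5982\ldots$ |
| Pal [Pa] | $3/5-6/1085=0.5944\ldots$ |
| Huang [H2] | $3/5-3/305=0.5901\ldots$ |
| Dasgupta–Leung–Young [DLY] | $4/7=0.5714\ldots$ |

The last exponent comes from the bound $T^{4/3+\varepsilon}$, proved in [DLY], for the second moment of a $\mathrm{GL}(3)$ $L$-function. To my knowledge, $4/7$ and $4/3$ are the best exponents previously known. For the Eisenstein analogue, the sixth moment of $\zeta$, more is known by methods specific to $\zeta$; see [FP].

Throughout, $\pi$ is a cuspidal automorphic representation of $\mathrm{GL}_3(\mathbb A_{\mathbb Q})$ with trivial central character, unramified at every finite place. Its Fourier coefficients are $A(m,n)$, so that $L(s,\pi)=\sum A(1,n)n^{-s}$. By Gelbart–Jacquet [GJ], $\mathrm{Sym}^2\phi$ is such a representation.

**Theorem 1.** *Unconditionally,*
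$$\Delta_2(X,\phi)\ll_{\phi,\varepsilon}X^{43/77+\varepsilon},\qquad \frac{43}{77}=\frac35-\frac{16}{385}=0.5584\ldots$$
*Moreover, if $\pi=\mathrm{Sym}^2\phi$, or if $A(1,n)\ll_\varepsilon n^{\varepsilon}$ for every $\varepsilon>0$, then*
$$\sum_{\ell n\le X}A(1,n)=L(1,\pi)X+O_{\pi,\varepsilon}(X^{43/77+\varepsilon}).$$

**Theorem 2.** *Unconditionally, for $T\ge1$,*
$$\int_{-T}^{T}|L(\tfrac12+it,\pi)|^2\,dt\ll_{\pi,\varepsilon}T^{43/34+\varepsilon}.$$

Both theorems follow from the next inequality. We write $n\sim N$ for $N\le n<2N$, and $S(a,n;c)=\sum^*_{d \bmod c}e((a\bar d+nd)/c)$.

**Theorem 3.** *Let $1\le K\le C$, $1\le D\le M$ and $Y\ge1$. Let $a(m,n)$ be complex numbers supported on $m,n\ge1$ with $m^2n\le M$. For either choice of sign,*
$$\sum_{c\sim C}\frac1c\sum_{\substack{k\sim K\\(k,c)=1}}\int_{-Y}^{Y}\Big|\sum_{m\mid c}\sum_n a(m,n)\,m\,S\Big(\bar k,\pm n;\frac cm\Big)(m^2n)^{-iy}\Big|^2dy\ll_\varepsilon (CMY)^\varepsilon\,\Delta\sum_{m,n}|a(m,n)|^2,$$
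*where*
$$\Delta=YD+\frac{YC^2K^2M^{1/2}}{D}+YC^{3/2}K^{1/2}+MK^{1/2}+CM^{1/2}.$$

### Method and credit

The general strategy is that of Aggarwal–Leung–Munshi [ALM] and of [DLY]. It consists of a circle method with small moduli, Voronoi summation, duality, Poisson summation, reciprocity, and bounds for twisted Kloosterman sums. The authors of [DLY] also mention keeping $k$ inside the large sieve, and report that this alone gives $4/3$ again. There are three new ingredients here.

1. The $y$-integral localises $m^2n$ to intervals of length about $M/Y$. We majorise each of these by a much longer interval, of length about $D$. This shortens the dual sum and lowers both its arithmetic and its archimedean conductor. The device is in the spirit of Huxley's subdivision [Hx].
2. We keep the divisor $m\mid c$ from the Voronoi formula inside the large sieve. The kernel arising from Poisson summation is then an exactly periodic function times a smooth factor (Lemma 4).
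3. For test vectors whose Fourier transform lies near rationals of small denominator, the length $D$ is a poor choice. We therefore choose the length separately for each frequency.

### Conventions and quoted results

We write $e(x)=e^{2\pi ix}$, $\hat w(\xi)=\int w(t)e(-t\xi)\,dt$ and $\tilde g(s)=\int_0^\infty g(x)x^{s-1}dx$. The product of the primes dividing $n$ is $\operatorname{rad}n$. The value of $\varepsilon$ may change from line to line, and $B$ denotes an arbitrarily large constant.

We use the approximate functional equation [IK, Theorem 5.3], the mean value theorem for Dirichlet polynomials [IK, Theorem 9.1], the bound $\int_{-T}^T|\zeta(\frac12+it)|^2dt\ll T^{1+\varepsilon}$, and the following four results.

**(A) Weil's bound** [We]. If $p\nmid ab$ and $\chi$ is a character mod $p$, then $|\sum^*_{x\bmod p}\chi(x)e((ax+b\bar x)/p)|\le2\sqrt p$.

**(B) Gallagher's lemma** [Ga, Theorem 1]. For a finite sequence $b_\nu$ and $Y\ge1$,
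$$\int_{-Y}^Y\Big|\sum_\nu b_\nu\nu^{-iy}\Big|^2dy\ll Y^2\int_0^\infty\Big|\sum_{x<\nu\le xe^{1/Y}}b_\nu\Big|^2\frac{dx}x .$$

**(C) The Rankin–Selberg bound** (see [JS], [Go]). We have $|A(m,n)|=|A(n,m)|$ and $\sum_{m^2n\le x}|A(n,m)|^2\ll_\pi x^{1+\varepsilon}$.

**(D) The Voronoi formula** [MS, Theorem 1.18]. For $g\in C_c^\infty(0,\infty)$, $(k,c)=1$ and $\sigma\ge\frac12$,
$$\sum_nA(1,n)e\Big(\frac{kn}c\Big)g(n)=\frac1{c^2}\sum_\pm\sum_{m\mid c}\sum_{n\ge1}A(n,m)\,m\,S\Big(\bar k,\pm n;\frac cm\Big)\frac1{2\pi i}\int_{(\sigma)}\Big(\frac{m^2n}{c^3}\Big)^{-s}\gamma_\pm(s)\tilde g(1-s)\,ds .$$
Here $\gamma_\pm(s)$ are fixed linear combinations of the ratios $L(s,\tilde\pi_\infty\otimes\mathrm{sgn}^j)/L(1-s,\pi_\infty\otimes\mathrm{sgn}^j)$, $j=0,1$. They are holomorphic for $\operatorname{Re}s\ge\frac12$ by [JS]. By Stirling's formula, $\gamma_\pm(s)\ll_{\sigma}(1+|s|)^{3\sigma-3/2}$ on the line $\operatorname{Re}s=\sigma$.

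## 2. The arithmetic kernel

For $c_1,c_2\ge1$ and $r\in\mathbb Z$, let
$$\mathcal D_r(c_1,c_2)=\{(d_1,d_2)\in\mathbb Z^2:\ \gcd(c_i,d_i)=1,\ d_1c_2-d_2c_1=r\}\big/\,\mathbb Z\cdot(c_1,c_2).$$
For $k_1,k_2\ge1$ with $(c_i,k_i)=1$, define
$$G_r=\sum_{m\mid(c_1,c_2)}\ \sum_{(d_1,d_2)\in\mathcal D_r(c_1/m,\,c_2/m)}e\Big(\frac{\overline{k_1d_1}}{c_1/m}-\frac{\overline{k_2d_2}}{c_2/m}\Big).$$
The set $\mathcal D_0(c_1,c_2)$ is empty unless $c_1=c_2$, and in that case $d_1=d_2$. Summing Ramanujan sums over $m$ gives
$$G_0=c_1\,\mathbf 1[c_1=c_2,\ k_1\equiv k_2 \bmod c_1].\tag{1}$$

For $r\ge1$ and $c_1,c_2\in\mathbb Z$, put
$$F(c_1,c_2)=F_{r,k_1,k_2}(c_1,c_2)=\mathbf 1[(c_1,k_1)=(c_2,k_2)=1]\sum_{x_1,x_2}e\Big(\frac{x_1}{rk_1}-\frac{x_2}{rk_2}\Big),$$
where the sum is over $x_i \bmod rk_i$ satisfying
$$c_1x_1+c_2\equiv0\ (\mathrm{mod}\ rk_1),\qquad c_2x_2\equiv c_1\ (\mathrm{mod}\ rk_2),\qquad x_1x_2\equiv-1\ (\mathrm{mod}\ r).\tag{2}$$
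The function $F$ is periodic in each variable modulo $q=r\operatorname{lcm}(k_1,k_2)$.

**Lemma 4.** *For $r,c_1,c_2\ge1$ with $(c_i,k_i)=1$,*
$$G_r=e\Big(\frac{c_2}{rk_1c_1}+\frac{c_1}{rk_2c_2}\Big)F(c_1,c_2).$$

*Proof.* Let $\mathcal X(c_1,c_2)$ be the set of $x\in(\mathbb Z/r\mathbb Z)^\times$ with $c_1x+c_2\equiv0 \pmod r$. Since $(c_i,k_i)=1$, the classes $x$ and $-\bar x$ lift uniquely to a solution $(x_1,x_2)$ of (2). Every solution arises in this way.

Put $m(x)=\gcd(c_1,(c_1x+c_2)/r)$, and call $x$ *primitive* if $m(x)=1$. The number $m(x)$ divides both $c_1$ and $c_2$. The elements of $\mathcal X(c_1,c_2)$ with $m(x)=m$ are exactly the primitive elements of $\mathcal X(c_1/m,c_2/m)$. Dividing $c_1,c_2$ by $m$ does not change the ratio $c_1/c_2$ and, by uniqueness, does not change the lifts $x_1,x_2$. It therefore suffices to give a bijection between $\mathcal D_r(c_1,c_2)$ and the primitive elements of $\mathcal X(c_1,c_2)$ under which
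$$\frac{\overline{k_1d_1}}{c_1}\equiv\frac{x_1}{rk_1}+\frac{c_2}{rk_1c_1},\qquad \frac{\overline{k_2d_2}}{c_2}\equiv\frac{x_2}{rk_2}-\frac{c_1}{rk_2c_2}\pmod 1.\tag{3}$$

Given $(d_1,d_2)$, consider the primitive vectors $v_i=(c_i,d_i)$. They satisfy $\det(v_2,v_1)=r$. Choose $u=(a,b)\in\mathbb Z^2$ with $\det(u,v_1)=ad_1-bc_1=1$. Then $v_2=ru-xv_1$ for an integer $x$, which is coprime to $r$ because $v_2$ is primitive. The class of $x$ mod $r$ depends only on the class of $(d_1,d_2)$. It is a primitive element of $\mathcal X(c_1,c_2)$, because $(c_1x+c_2)/r=a$ is coprime to $c_1$.

Conversely, let $x$ be primitive. Put $a=(c_1x+c_2)/r$, solve $ad_1-bc_1=1$, and set $d_2=rb-xd_1$. This determines $(d_1,d_2)$ modulo $\mathbb Z\cdot(c_1,c_2)$ and inverts the construction.

The integer $(c_1x_1+c_2)/r$ is divisible by $k_1$ and is congruent to $a\equiv\bar d_1 \pmod{c_1}$. This gives the first congruence in (3). The vector $u'=(x_2v_2-v_1)/r$ is integral and satisfies $\det(u',v_2)=1$. So its first coordinate $(c_2x_2-c_1)/r$, which is divisible by $k_2$, is congruent to $\bar d_2\pmod{c_2}$. This gives the second congruence. ∎

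Write
$$F(c_1,c_2)=\sum_{a_1,a_2\bmod q}\hat F(a_1,a_2)\,e\Big(\frac{a_1c_1+a_2c_2}q\Big),\qquad h_i=\frac q{rk_i}.$$
The *squarefull part* of $k$ is the product of the prime powers $p^n\,\|\,k$ with $n\ge2$. For a fixed squarefull $z\ge1$, put
$$\Omega(r)=\Big(\frac{zr}{\operatorname{rad}(z)\operatorname{rad}(zr)}\Big)^{1/2},\qquad\text{so that}\quad\Omega(1)=\frac{z^{1/2}}{\operatorname{rad}z}.$$

**Lemma 5.**

1. *$\hat F(a_1,a_2)=0$ unless $(a_1,h_1)=(a_2,h_2)=1$.*
2. *If $k_1$ and $k_2$ both have squarefull part $z$, then the $q\times q$ matrix $\hat F$ has operator norm $\ll q^{-1/2+\varepsilon}\Omega(r)$.*

*Proof.* (1) Suppose $(c_2,k_2)=1$, and let $\bar c_2$ be the inverse of $c_2$ mod $k_2$. The substitution $x_2\mapsto x_2+rk_1\bar c_2$ in (2) gives
$$F(c_1+rk_1,c_2)=e(-k_1\bar c_2/k_2)\,F(c_1,c_2).$$
The multiplier is a root of unity of exact order $k_2/(k_1,k_2)=h_1$. The same translation multiplies $e(a_1c_1/q)$ by $e(a_1/h_1)$. Hence only frequencies with $(a_1,h_1)=1$ occur. The second variable is treated in the same way.

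(2) We have $\|\hat F\|=\|F\|/q$, where $F$ is viewed as a $q\times q$ matrix. By the Chinese remainder theorem, $F$ is the tensor product over $p^n\,\|\,q$ of matrices $F_p$ indexed by $\mathbb Z/p^n\mathbb Z$. The matrix $F_p$ is defined like $F$, with $r,k_1,k_2$ replaced by their $p$-parts $r',k_1',k_2'$, and with a phase
$$e\Big(\frac{\alpha_1x_1}{r'k_1'}+\frac{\alpha_2x_2}{r'k_2'}\Big),\qquad p\nmid\alpha_1\alpha_2 .$$
The conditions (2) are symmetric under $(c_1,k_1,x_1)\leftrightarrow(c_2,k_2,-x_2)$. So we may assume $r'k_1'=p^n$ and $r'k_2'=p^l$ with $l\le n$.

If $l=0$, then $F_p(c_1,c_2)=\mathbf 1[p\nmid c_1]\,e(-\alpha_1c_2\bar c_1/p^n)$. Its rows are orthogonal, so $\|F_p\|=p^{n/2}$.

If $l\ge1$, the conditions say that $x_1$ is a unit, that $c_2\equiv-x_1c_1\pmod{p^n}$, and that $x_2\equiv-\bar x_1\pmod{p^l}$. Thus $F_p$ is obtained from the matrix
$$\sum_{x\bmod p^n}^{*}e\Big(\frac{\alpha_1x-\alpha_2p^{n-l}\bar x}{p^n}\Big)\mathbf 1[c_2\equiv-xc_1\bmod p^n]$$
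by setting some (possibly no) rows and columns to zero. Multiplication by units defines a unitary representation of the abelian group $(\mathbb Z/p^n\mathbb Z)^\times$ on $\ell^2(\mathbb Z/p^n\mathbb Z)$. Diagonalising it gives
$$\|F_p\|\le\max_{\chi\bmod p^n}\Big|\sum_{x\bmod p^n}^{*}\chi(x)\,e\Big(\frac{\alpha_1x-\alpha_2p^{n-l}\bar x}{p^n}\Big)\Big|.$$
For $n=1$ this is at most $2\sqrt p$ by (A). For $n\ge2$, there is an integer $b$ with $\chi(1+yp^{n-1})=e(by/p)$ for all $y$. Replace $x$ by $x(1+yp^{n-1})$ and average over $y$ mod $p$. Only those $x$ with $\alpha_1x+\alpha_2p^{n-l}\bar x+b\equiv0\pmod p$ survive. They lie in at most two classes mod $p$, so the sum is at most $2p^{n-1}$.

Altogether,
$$\|F\|^2\ll q^{1+\varepsilon}\prod_{p^n\|q,\ n\ge2}p^{n-2}.$$
If $p\mid z$ then $n=v_p(zr)$, and if $p\nmid z$ then $n\le v_p(r)+1$. So the product is at most $\Omega(r)^2$. ∎

By Rankin's trick, for $R\ge1$,
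$$\sum_{r\le R}\frac1{\operatorname{rad}(zr)}\le\frac{R^\varepsilon}{\operatorname{rad}z}\prod_{p\mid z}\frac1{1-p^{-\varepsilon}}\prod_{p\nmid z}\Big(1+\frac1{p(p^\varepsilon-1)}\Big)\ll\frac{(zR)^\varepsilon}{\operatorname{rad}z}.$$
In particular,
$$\sum_{r\le R}\Omega(r)^2\ll(zR)^\varepsilon\,\Omega(1)^2R,\qquad\sum_{r\le R}\frac1{\operatorname{rad}r}\ll R^\varepsilon.\tag{4}$$

## 3. A counting lemma

Let $R,\eta>0$, $H\ge1$ and $\theta\in\mathbb R$. Define
$$\nu(\theta;r,h)=\#\Big\{a\in\mathbb Z:\ (a,h)=1,\ \Big|\theta-\frac a{rh}\Big|\le\eta\Big\},\qquad \Sigma(\theta)=\sum_{r\le R}\sum_{h\le H}\frac{\Omega(r)}{r\,h^{1/2}}\,\nu(\theta;r,h).$$
Let $f$ be the least denominator of a rational number in $[\theta-\eta,\theta+\eta]$. Call $\theta$ *isolated* if $2fRH\eta<1$.

**Lemma 6.** *We have*
$$\Sigma(\theta)\ll(2+zRH)^\varepsilon\,\Omega(1)\times\begin{cases}f^{-1/2}&\text{if $\theta$ is isolated},\\[2pt] RH^{3/2}\eta+(RH\eta)^{1/2}&\text{otherwise}.\end{cases}$$

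*Proof.* We suppress factors $(2+zRH)^\varepsilon$. It suffices to bound the part $\Sigma'$ of the sum with $r\sim R_1$ and $h\sim H_1$, where $1\le R_1\le R$ and $1\le H_1\le H$. Let $n_r$ be the number of pairs $(h,a)$ counted in $\Sigma'$ for a given $r$. Let $\mathcal R$ be the set of $r$ with $n_r\ge1$.

Each triple $(r,h,a)$ that is counted gives a rational $a/(rh)$ in $[\theta-\eta,\theta+\eta]$. Its reduced denominator $g$ divides $rh$, so $f\le g\le4R_1H_1$. For a given $g$, the divisor bound shows that there are $\ll R_1H_1/g$ pairs $(r,h)$ with $g\mid rh$.

Suppose that $\theta$ is isolated, and let $b/f$ lie in the interval. Any other rational of denominator at most $RH$ differs from $b/f$ by at least $1/(fRH)>2\eta$. So every $a/(rh)$ that is counted equals $b/f$. Since $(a,h)=1$, it follows that $n_r\le1$. Also $|\mathcal R|\ll R_1H_1/f$. Cauchy's inequality and (4) give
$$\Sigma'\ll\Omega(1)H_1^{-1/2}(|\mathcal R|/R_1)^{1/2}\ll\Omega(1)f^{-1/2}.$$

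Now suppose that $\theta$ is not isolated, so that $1/f\le2RH\eta$. The interval contains $O(1+G^2\eta)$ reduced fractions with denominator $g\sim G$. Summing over $G=f,2f,4f,\ldots$ up to $4R_1H_1$ gives
$$|\mathcal R|\ll R_1H_1\big(f^{-1}+R_1H_1\eta\big)\ll R_1H_1\cdot RH\eta .$$
For fixed $r$, the reduced fractions $a/h$ are spaced by at least $1/(4H_1^2)$ and lie in an interval of length at most $4R_1\eta$. Hence $n_r\le\mathbf 1[r\in\mathcal R]+16R_1H_1^2\eta$. Cauchy's inequality and (4) now give
$$\Sigma'\ll\Omega(1)H_1^{-1/2}\big((|\mathcal R|/R_1)^{1/2}+R_1H_1^2\eta\big)\ll\Omega(1)\big((RH\eta)^{1/2}+RH^{3/2}\eta\big).\qquad∎$$

## 4. Proof of Theorem 3

Put $P=2CMY$. Fix a smooth real function $W$, supported in $[\frac12,3]$ and equal to $1$ on $[1,2]$. For squarefull $z<2K$, let $\mathcal K_z$ be the set of $k\sim K$ with squarefull part $z$. For $\beta\in\ell^2(\mathbb Z\times\mathcal K_z)$, $m\ge1$ and $n\in\mathbb Z$, put
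$$v_\beta(m,n)=C^{-1/2}\sum_{k\in\mathcal K_z}\ \sum_{\substack{c\equiv0\,(m)\\(c,k)=1}}W\Big(\frac cC\Big)\beta(c,k)\,m\,S\Big(\bar k,n;\frac cm\Big).$$
We impose no support condition on $\beta$. This will allow sharp cutoffs on the Fourier side.

**Proposition 7.** *Let $\frac13\le x\le M$ and $I=(x,x+2x/Y]$. For either sign and every $\beta$,*
$$\mathcal E(\beta):=\sum_{\substack{m\ge1,\ n\in\mathbb Z\\ \pm m^2n\in I}}|v_\beta(m,n)|^2\ll P^\varepsilon\Big(\frac MY+\frac{\Delta_0}{\operatorname{rad}z}\Big)\|\beta\|^2,$$
*where*
$$\Delta_0=D+\frac{C^2K^2M^{1/2}}D+C^{3/2}K^{1/2}+\frac{CM^{1/2}}Y .$$

*Proof.* **Step 1: Poisson summation.** Fix an even Schwartz function $w_0\ge0$ such that $w_0\ge1$ on $[0,2]$ and $\hat w_0$ is supported in $[-1,1]$. Let $\Lambda$ be any length with $x/Y\le\Lambda\le2M$, and put $w(t)=w_0((t\mp x)/\Lambda)$. Then
$$\mathcal E(\beta)\le\sum_{m\ge1}\sum_{n\in\mathbb Z}w(m^2n)|v_\beta(m,n)|^2 .$$
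Expand the square and open the Kloosterman sums. By Poisson summation,
$$m^2\sum_{n\in\mathbb Z}w(m^2n)e(n\varphi)=\sum_{j\in\mathbb Z}\hat w\Big(\frac{j-\varphi}{m^2}\Big),\qquad \varphi=\frac{d_1}{c_1/m}-\frac{d_2}{c_2/m}.$$
Absorb $j$ into $d_1$, and put $r=d_1c_2/m-d_2c_1/m$. The argument of $\hat w$ becomes $-r/(c_1c_2)$, which does not involve $m$. Hence
$$\mathcal E(\beta)\le\frac1C\sum_{k_1,k_2}\ \sum_{\substack{c_1,c_2\\(c_i,k_i)=1}}\beta(c_1,k_1)\overline{\beta(c_2,k_2)}\,W\Big(\frac{c_1}C\Big)W\Big(\frac{c_2}C\Big)\sum_{r\in\mathbb Z}\hat w\Big(\frac{-r}{c_1c_2}\Big)G_r .$$
By (1) and $K\le C$, the term $r=0$ contributes $O(\Lambda\|\beta\|^2)$. The contributions of $r$ and $-r$ are complex conjugates. Put
$$R=\frac{9C^2}\Lambda,\qquad Z=1+\frac{9x}\Lambda .$$
Only $|r|\le R$ occurs. By Lemma 4,
$$\mathcal E(\beta)\ll\Lambda\|\beta\|^2+\frac\Lambda C\sum_{1\le r\le R}\sum_{k_1,k_2}|\mathcal B(r,k_1,k_2)|,\tag{5}$$
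where
$$\mathcal B(r,k_1,k_2)=\sum_{c_1,c_2}\beta(c_1,k_1)\overline{\beta(c_2,k_2)}\,F(c_1,c_2)\,\Phi\Big(\frac{c_1}C,\frac{c_2}C\Big)$$
and
$$\Phi(s,t)=\Big[W(s)W(t)\,\hat w_0\Big(\frac{r\Lambda}{C^2st}\Big)e\Big(\frac t{rk_1s}+\frac s{rk_2t}\Big)\Big]\,e\Big(\pm\frac\lambda{st}\Big),\qquad\lambda=\frac{rx}{C^2}.$$
Since $r\le R$, we have $rZ/R\le1+\lambda\le Z$.

**Step 2: the bilinear forms.** The factor in square brackets is supported in $[\frac12,3]^2$, and each of its derivatives is bounded uniformly in all the parameters. This has two consequences.

First, integration by parts gives
$$\hat\Phi(\xi_1,\xi_2)\ll_B\big(1+(|\xi_1|+|\xi_2|)/Z\big)^{-B}.\tag{6}$$
Second, the integral operator on $L^2(\mathbb R)$ with kernel $\Phi$ has norm
$$\|\Phi\|\ll(1+\lambda)^{-1/2}\le\Big(\frac R{rZ}\Big)^{1/2}.\tag{7}$$
This is trivial if $\lambda\le1$. If $\lambda>1$, separate the variables in the bracket by Fourier inversion, substitute $s\mapsto1/s$ and $t\mapsto1/t$, and apply Plancherel's theorem to the kernel $e(\pm\lambda st)$.

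Let $b_k(\xi)=\sum_c\beta(c,k)e(c\xi)$, an element of $L^2(\mathbb R/\mathbb Z)$. Fourier inversion gives
$$\mathcal B=\sum_{a_1,a_2\bmod q}\iint\hat F(a_1,a_2)\,C^2\hat\Phi(Cu_1,Cu_2)\,b_{k_1}\Big(\frac{a_1}q+u_1\Big)\overline{b_{k_2}\Big(-\frac{a_2}q-u_2\Big)}\,du_1\,du_2 .$$
All the parameters are bounded by a fixed power of $P$. So by (6) we may restrict to $|u_i|\le P^\varepsilon Z/C$, with an error $O(P^{-B}\|\beta\|^2)$. By Lemma 5(1) we may restrict to $(a_i,h_i)=1$.

The kernel of this form is the tensor product of the matrix $\hat F$ and the kernel $C^2\hat\Phi(Cu_1,Cu_2)$. By Plancherel's theorem and rescaling, the latter has operator norm $C\|\Phi\|$. Put
$$\eta=\frac{2P^\varepsilon KZ}{C},\qquad H=\frac{2K}z,$$
and use the notation of Section 3 with these $R,H,\eta$. Since $q=rk_ih_i$ and $k_i<2K$,
$$\sum_{\substack{a\bmod q\\(a,h_i)=1}}\int_{|u|\le P^\varepsilon Z/C}\Big|b_{k_i}\Big(\pm\Big(\frac aq+u\Big)\Big)\Big|^2du\le\int_0^1|b_{k_i}(\xi)|^2\,\nu(k_i\xi;r,h_i)\,d\xi .$$
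Lemma 5(2), the bound (7) and the arithmetic–geometric mean inequality give
$$|\mathcal B|\ll P^\varepsilon C\Big(\frac R{KZ}\Big)^{1/2}\sum_{i=1}^2\frac{\Omega(r)}{r\,h_i^{1/2}}\int_0^1|b_{k_i}(\xi)|^2\,\nu(k_i\xi;r,h_i)\,d\xi+P^{-B}\|\beta\|^2 .$$
Since $z\mid(k_1,k_2)$, we have $h_1=k_2/(k_1,k_2)\le H$. Given $k_1$ and $h_1$, the number of possible $k_2$ is at most the number of divisors of $k_1$. The same holds with the indices exchanged. Substituting in (5), we obtain, for every $\beta$ and every admissible $\Lambda$,
$$\mathcal E(\beta)\ll P^\varepsilon\sum_{k\in\mathcal K_z}\int_0^1|b_k(\xi)|^2\,\mu_\Lambda(k\xi)\,d\xi,\qquad\mu_\Lambda(\theta)=\Lambda+\Lambda\Big(\frac R{KZ}\Big)^{1/2}\Sigma(\theta).\tag{8}$$

**Step 3: a length for each frequency.** Put
$$\Lambda_0=Dz^{-1/2}+x/Y,\qquad\Lambda_j=2^{-j}\Lambda_0\quad(0\le j\le J),$$
where $J$ is defined by $x/Y\le\Lambda_J<2x/Y$. Then $J\ll\log P$, and every $\Lambda_j$ is admissible. Let $R_j,Z_j,\eta_j,f_j,\mu_j$ be the quantities attached to $\Lambda_j$. The $\eta_j$ increase with $j$, and
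$$f_{j+1}\le f_j,\qquad R_{j+1}\eta_{j+1}\le4R_j\eta_j .$$
Since $\Lambda_jR_j=9C^2$, we have for every $j$
$$\Lambda_j\Big(\frac{R_j}{KZ_j}\Big)^{1/2}(R_jH\eta_j)^{1/2}\ll P^\varepsilon C^{3/2}(K/z)^{1/2}.\tag{9}$$
We now assign a level $j(\theta)$ to each $\theta\in\mathbb R$, and apply Lemma 6 at that level.

*Case 1: $\theta$ is isolated at no level.* Take $j(\theta)=0$. We have $\Lambda_0\ge Dz^{-1/2}$ and $Z_0\ll Mz^{1/2}/D$. Therefore
$$\Lambda_0\Big(\frac{R_0}{KZ_0}\Big)^{1/2}R_0H^{3/2}\eta_0\ll P^\varepsilon\frac{C^2K^2}{z^{3/2}}\Big(\frac{Z_0}{\Lambda_0}\Big)^{1/2}\ll P^\varepsilon\frac{C^2K^2M^{1/2}}{zD}.$$
The other term in Lemma 6 is covered by (9).

In the remaining cases, let $j=j(\theta)$ be the largest level at which $\theta$ is isolated.

*Case 2: $j<J$.* Then $\theta$ is not isolated at level $j+1$, so
$$f_j^{-1}\le f_{j+1}^{-1}\le2R_{j+1}H\eta_{j+1}\le8R_jH\eta_j .$$
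Thus the term $f_j^{-1/2}$ in Lemma 6 is covered by (9).

*Case 3: $j=J$.* Use $f_J\ge1$, $R_J/Z_J\le C^2/x$ and $\Lambda_J<2x/Y$. These give
$$\Lambda_J\Big(\frac{R_J}{KZ_J}\Big)^{1/2}f_J^{-1/2}\le\frac{2CM^{1/2}}{YK^{1/2}}.$$

In all three cases,
$$\mu_{j(\theta)}(\theta)\ll\frac D{z^{1/2}}+\frac MY+P^\varepsilon\frac{z^{1/2}}{\operatorname{rad}z}\Big(\frac{C^2K^2M^{1/2}}{zD}+\frac{C^{3/2}K^{1/2}}{z^{1/2}}+\frac{CM^{1/2}}{YK^{1/2}}\Big)\ll P^\varepsilon\Big(\frac MY+\frac{\Delta_0}{\operatorname{rad}z}\Big).\tag{10}$$
The last step uses $\operatorname{rad}z\le z^{1/2}\ll K^{1/2}$.

Finally, write $\beta=\sum_{j=0}^J\beta_j$, where $\beta_j(\cdot,k)$ has Fourier series $b_k(\xi)\mathbf 1[j(k\xi)=j]$. Since $v_\beta$ is linear in $\beta$,
$$\mathcal E(\beta)\le(J+1)\sum_j\mathcal E(\beta_j).$$
Apply (8) to $\beta_j$ with $\Lambda=\Lambda_j$. The proposition follows from (10) and Parseval's identity. ∎

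*Proof of Theorem 3.* Apply the duality principle to Proposition 7, and sum over the $O(K^{1/2})$ squarefull numbers $z<2K$ using (4). Since $e^{1/Y}\le1+2/Y$, we obtain for $\frac13\le x\le M$
$$\sum_{c\sim C}\frac1c\sum_{\substack{k\sim K\\(k,c)=1}}\Big|\sum_{\substack{m\mid c,\ n\ge1\\x<m^2n\le xe^{1/Y}}}a(m,n)\,m\,S\Big(\bar k,\pm n;\frac cm\Big)\Big|^2\ll P^\varepsilon\Big(\frac{MK^{1/2}}Y+\Delta_0\Big)\sum_{x<m^2n\le xe^{1/Y}}|a(m,n)|^2 .$$
For other $x>0$ both sides vanish. Integrate against $Y^2\,dx/x$ and apply (B). On the right, each pair $(m,n)$ receives total weight $Y$. Since $MK^{1/2}+Y\Delta_0=\Delta$, the theorem follows. ∎

## 5. Proof of Theorem 2

**Proposition 8.** *Let $V$ be a fixed smooth function supported in $[1,2]$. For $T^{5/4}\le N\le T^{23/15}$,*
$$\mathcal M:=\frac1N\int_{T\le|t|\le2T}\Big|\sum_nA(1,n)V\Big(\frac nN\Big)n^{-it}\Big|^2dt\ll N^{1/17}T^{20/17+\varepsilon}.$$

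*Proof.* We may assume that $T$ is large.

**Step 1: additive characters.** Put
$$\mathcal S(\alpha)=\sum_nA(1,n)V(n/N)e(n\alpha),\qquad\mathcal A=\Big\{\alpha\in\mathbb R:\ \frac T{50N}\le|\alpha|\le\frac{2T}N\Big\}.$$
Let $u_t(x)=W(x/N)x^{-it}$, with $W$ as in Section 4. The Dirichlet polynomial in $\mathcal M$ equals $\int_{\mathbb R}\mathcal S(\alpha)\hat u_t(\alpha)\,d\alpha$. For $\alpha\notin\mathcal A$, integration by parts gives $\hat u_t(\alpha)\ll N(T+N|\alpha|)^{-B}$. So, up to $O(T^{-B})$, the polynomial equals
$$\int_0^\infty W(x/N)\,\psi(x)\,x^{-it}dx,\qquad\psi(x)=\int_{\mathcal A}\mathcal S(\alpha)e(-\alpha x)\,d\alpha .$$
Plancherel's theorem, first for the Mellin transform and then for the Fourier transform, gives
$$\mathcal M\ll1+\int_{\mathbb R}|\psi(x)|^2dx=1+\int_{\mathcal A}|\mathcal S(\alpha)|^2d\alpha .$$

**Step 2: rational approximation.** Put
$$Q=N^{10/17}T^{-4/17}.$$
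In our range of $N$ we have $Q^2\le N$ and $QT/N\ge T^{2/15}$. By Dirichlet's theorem, each $\alpha\in\mathcal A$ can be written as $k/c+\delta$ with $(k,c)=1$, $1\le c\le Q$ and $|\delta|\le1/(cQ)$. Since $1/Q=o(T/N)$, we have $|k|\asymp cT/N$. In particular $k\ne0$.

After a dyadic decomposition, it suffices to bound
$$\mathcal M(C,K)=\sum_{c\sim C}\ \sum_{\substack{|k|\sim K\\(k,c)=1}}\int_{|\delta|\le1/(CQ)}\Big|\mathcal S\Big(\frac kc+\delta\Big)\Big|^2d\delta$$
for $1\le C\le Q$ and $1\le K\asymp CT/N$. Note that $K\le C$.

**Step 3: Voronoi summation.** Put
$$Y_1=\frac N{CQ}\ge1,\qquad Y=T^\varepsilon Y_1,\qquad M=T^\varepsilon\frac{N^2}{Q^3}.$$
Apply (D) with $g_\delta(x)=V(x/N)e(\delta x)$. Since $|\delta|N\le Y_1$, integration by parts gives
$$\tilde g_\delta(1-\sigma-iy)\ll N^{1-\sigma}(1+|y|/Y_1)^{-B}.$$
We also have $c^3Y_1^3/N\asymp N^2/Q^3$. Hence the integral in (D) is $\ll_\sigma N(m^2nQ^3/N^2)^{-\sigma}$. Taking $\sigma$ large shows that the terms with $m^2n>M$ contribute $O(T^{-B})$.

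In the remaining terms, take $\sigma=\frac12$ and truncate the integral at $|y|\le Y$. This gives
$$\mathcal S\Big(\frac kc+\delta\Big)=\frac1{2\pi\sqrt c}\int_0^\infty V\Big(\frac xN\Big)e(\delta x)\,x^{-1/2}\int_{-Y}^YE(y)x^{-iy}\,dy\,dx+O(T^{-B}),$$
where
$$E(y)=c^{3iy}\sum_\pm\gamma_\pm(\tfrac12+iy)\sum_{m\mid c}\ \sum_{n\le M/m^2}\frac{A(n,m)}{(m^2n)^{1/2+iy}}\,m\,S\Big(\bar k,\pm n;\frac cm\Big).$$
The function $E$ does not depend on $\delta$. Extend the $\delta$-integral of the square of the main term to $\mathbb R$, and apply Plancherel's theorem twice. We obtain
$$\int_{|\delta|\le1/(CQ)}\Big|\mathcal S\Big(\frac kc+\delta\Big)\Big|^2d\delta\ll\frac1c\int_{-Y}^Y|E(y)|^2dy+T^{-B}.$$

**Step 4: the large sieve.** We have $\gamma_\pm(\frac12+iy)\ll1$. Replacing $k$ by $-k$ only changes the sign of $n$ in the Kloosterman sum. So Theorem 3 applies, with $a(m,n)=A(n,m)(m^2n)^{-1/2}$ for $m^2n\le M$. By (C), $\sum|a(m,n)|^2\ll T^\varepsilon$.

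Choose $D=MC/Q$. Since $Q^2\le N$ we have $M\ge Q$, and so $1\le D\le M$. Using $C\le Q$ and $K\ll CT/N$ in each of the five terms of $\Delta$, we find
$$\mathcal M(C,K)\ll T^\varepsilon\Big(\frac{N^3}{Q^5}+\frac{Q^{7/2}T^2}{N^2}+(NT)^{1/2}+\frac{N^{3/2}T^{1/2}}{Q^{5/2}}+\frac N{Q^{1/2}}\Big).$$
With our choice of $Q$, the first two terms both equal $N^{1/17}T^{20/17}$. The other three are
$$(NT)^{1/2},\qquad N^{1/34}T^{37/34},\qquad N^{12/17}T^{2/17}.$$
Each of these is at most $N^{1/17}T^{20/17}$ when $N\le T^{23/15}$. ∎

*Proof of Theorem 2.* Let $T$ be large and $T\le|t|\le2T$. The approximate functional equation and a smooth partition of unity give
$$L(\tfrac12+it,\pi)\ll1+T^\varepsilon\sum_{N}N^{-1/2}\int_{|v|\le T^\varepsilon}\Big|\sum_nA(1,n)V\Big(\frac nN\Big)n^{-i(t+v)}\Big|\,dv .$$
Here $V$ is a fixed smooth function supported in $[1,2]$, and $N$ runs over $O(\log T)$ values up to $T^{3/2+\varepsilon}$.

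Square, apply Cauchy's inequality, and integrate over $t$. The terms with $N\ll T^{5/4}$ contribute $O(T^{5/4+\varepsilon})$, by the mean value theorem and (C). For the other terms, apply Proposition 8 on the $O(1)$ dyadic ranges containing $|t+v|$. They contribute
$$\ll T^{3/34+20/17+\varepsilon}=T^{43/34+\varepsilon}.$$
Summing over dyadic $T$ completes the proof. ∎

## 6. Proof of Theorem 1

Write $\zeta(s)L(s,\pi)=\sum\rho(n)n^{-s}$, and let $T=X^{34/77}$ with $X$ large. Choose smooth functions $\omega_\pm$ on $[0,\infty)$ with
$$\mathbf 1_{[0,1-1/T]}\le\omega_-\le\mathbf 1_{[0,1]}\le\omega_+\le\mathbf 1_{[0,1+1/T]},\qquad\omega_\pm^{(j)}\ll_jT^j .$$
Then $\tilde\omega_\pm(1)=1+O(1/T)$. Integration by parts gives $\tilde\omega_\pm(s)\ll|s|^{-1}(1+|s|/T)^{-B}$ for $\frac12\le\operatorname{Re}s\le2$.

By Cauchy's inequality, Theorem 2 and the second moment of $\zeta$,
$$\int_{-U}^U|\zeta(\tfrac12+it)L(\tfrac12+it,\pi)|\,dt\ll U^{77/68+\varepsilon}\qquad(U\ge1).$$
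Apply Mellin inversion and move the contour to $\operatorname{Re}s=\frac12$, crossing the pole at $s=1$. This gives
$$\sum_n\rho(n)\omega_\pm\Big(\frac nX\Big)=L(1,\pi)X+O\Big(\frac XT+X^{1/2}T^{9/68+\varepsilon}\Big)=L(1,\pi)X+O(X^{43/77+\varepsilon}).$$

If $A(1,n)\ll n^\varepsilon$, then $\rho(n)\ll n^\varepsilon$, and removing the smoothing costs $O(X^{1+\varepsilon}/T)$. If $\pi=\mathrm{Sym}^2\phi$, then
$$\zeta(s)L(s,\pi)=\zeta(2s)\sum_n\lambda_\phi(n)^2n^{-s},$$
so $\rho(n)\ge0$, and $\sum_{n\le X}\rho(n)$ lies between the two smoothed sums. In both cases the second assertion of Theorem 1 follows.

Finally, for $\pi=\mathrm{Sym}^2\phi$ we have $\lambda_\phi(n)^2=\sum_{d^2\mid n}\mu(d)\rho(n/d^2)$, where $\mu$ is the Möbius function. Since $2\cdot\frac{43}{77}>1$,
$$\sum_{n\le X}\lambda_\phi(n)^2=\sum_{d\le\sqrt X}\mu(d)\Big(L(1,\pi)\frac X{d^2}+O\big((X/d^2)^{43/77+\varepsilon}\big)\Big)=\frac{L(1,\mathrm{Sym}^2\phi)}{\zeta(2)}X+O(X^{43/77+\varepsilon}).\qquad∎$$

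## References

[ALM] K. Aggarwal, W. H. Leung, R. Munshi, *Short second moment bound and subconvexity for GL(3) L-functions*, preprint (2022).

[DLY] A. Dasgupta, W. H. Leung, M. P. Young, *The second moment of the GL₃ standard L-function on the critical line*, arXiv:2407.06962.

[FP] A. de Faveri, M. Pandey, *The sixth moment of the Riemann zeta function*, arXiv:2610.01035.

[Ga] P. X. Gallagher, *A large sieve density estimate near σ = 1*, Invent. Math. 11 (1970), 329–339.

[GJ] S. Gelbart, H. Jacquet, *A relation between automorphic representations of GL(2) and GL(3)*, Ann. Sci. École Norm. Sup. 11 (1978), 471–542.

[Go] D. Goldfeld, *Automorphic Forms and L-functions for the Group GL(n,ℝ)*, Cambridge University Press, 2006.

[H1] B. Huang, *On the Rankin–Selberg problem*, Math. Ann. 381 (2021); arXiv:2002.00591.

[H2] B. Huang, *On the Rankin–Selberg problem, II*, arXiv:2307.11479.

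[Hx] M. N. Huxley, *On the difference between consecutive primes*, Invent. Math. 15 (1972), 164–170.

[IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, Amer. Math. Soc., 2004.

[JS] H. Jacquet, J. A. Shalika, *On Euler products and the classification of automorphic representations I*, Amer. J. Math. 103 (1981), 499–558.

[MS] S. D. Miller, W. Schmid, *Automorphic distributions, L-functions, and Voronoi summation for GL(3)*, Ann. of Math. 164 (2006), 423–488.

[Pa] S. Pal, *Second moment of degree three L-functions*, preprint (2022).

[Ra] R. A. Rankin, *Contributions to the theory of Ramanujan's function τ(n) and similar arithmetical functions II*, Proc. Cambridge Philos. Soc. 35 (1939), 357–372.

[Se] A. Selberg, *Bemerkungen über eine Dirichletsche Reihe, die mit der Theorie der Modulformen nahe verbunden ist*, Arch. Math. Naturvid. 43 (1940), 47–50.

[We] A. Weil, *On some exponential sums*, Proc. Nat. Acad. Sci. USA 34 (1948), 204–207.
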